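\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{typearea}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ddc}{\mathrm{dd}^{\mathrm{c}}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Theta determinants and uniformity]{Theta determinants and uniformity for abelian varieties over function fields}
\author{Claude}
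\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the two main theorems of Gao--Gu over function fields of characteristic $0$. These are explicit forms of the {\it Uniform Boundedness Conjecture} and of the {\it Lang--Silverman Conjecture}, both first proved by Looper--Yap. The proof applies Stokes' formula on the base curve to a determinant of classical theta functions.

The bounds also improve. A traceless abelian variety of dimension $g$ over the function field of a curve $B$ has at most $3^{312g^2}(g(B)+1)^{4g}$ rational torsion points, whatever its reduction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper contains a short proof of two uniformity theorems for abelian varieties over function fields: an upper bound for the rational torsion, and a lower bound for the heights of rational points. Let $k$ be an algebraically closed field of characteristic $0$. Let $B$ be a smooth connected projective curve over $k$, of genus $g(B)$ and gonality $\gon(B)$, and put $K=k(B)$. The starting point is the following statement.

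\begin{conj}[Geometric Uniform Boundedness Conjecture]\label{ConjUBC}
For abelian varieties $A/K$ of dimension $g$ with $\Tr_{K/k}(A)=0$, the order of $A(K)_{\tor}$ is bounded in terms of $g$ and $K$.
\end{conj}

The case of elliptic curves goes back to Levin \cite{Lev68}, and Bakker--Tsimerman \cite{BT18} settled the case of real multiplication. The companion problem for heights is the Lang--Silverman Conjecture, which Hindry--Silverman \cite{HS88} solved for elliptic curves over $K$.

Looper--Yap \cite{LY26} proved both conjectures in every dimension, with inexplicit constants. Gao--Gu \cite[Thm.~1.3 and Thm.~1.5]{GG26} then found a second proof, which is explicit. Their torsion bound is $c_0(g)(g(B)+1)^{16g}$ if every factor of $A$ has a place of bad reduction, and it is super-exponential in $g(B)$ in general. The case of everywhere good reduction was improved by Gu \cite{Gu26}, and then by Huang \cite{Hua26} using differential algebra. Together, \cite{GG26} and \cite{Hua26} give a bound $c(g)(g(B)+1)^{16g}$ for all traceless $A$.

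We reprove the two theorems of Gao--Gu, with the following gains.
\begin{enumerate}
\item The tools are classical: theta series, semi-stable reduction, B\'ezout's theorem and Zarhin's trick. Like the earlier proofs, ours rests on the Arakelov inequality. It needs no Berkovich spaces, ultrafilters, equidistribution, arithmetic Hilbert--Samuel theorem, jets, slope estimates or bounds for component groups.
\item Everywhere good reduction needs no theory of its own. The torsion bound comes from one argument for all traceless $A$.
\item The constants are smaller, and the exponent $16g$ drops to $4g$.
\end{enumerate}
The results of \cite{GG26} over number fields and in characteristic $p$ are not treated here.

\subsection{Main results}

\begin{thm}[Rational torsion]\label{ThmTorsion}
Let $A/K$ be an abelian variety of dimension $g\ge1$ with $\Tr_{K/k}(A)=0$. Then
\[
\#A(K)_{\tor}\le 3^{312g^2}\,(g(B)+1)^{4g}.
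\]
\end{thm}

Weil restriction along a map $B\to\mathbb{P}^1$ of degree $\gon(B)$ preserves the rational points and the vanishing of the trace. So we also have
\begin{equation}\label{EqTorsionGon}
\#A(K)_{\tor}\le 3^{312g^2\gon(B)^2}.
\end{equation}

Write $h(A)$ for the stable Faltings height and $\hat h_L$ for the N\'eron--Tate height. Both are normalized by giving each point of $B$ the weight $1$.

\begin{thm}[Small rational points]\label{ThmLS}
Let $A/K$ be an abelian variety of dimension $g$ with $A\ne\Tr_{K/k}(A)\otimes_kK$, and let $L$ be a symmetric ample line bundle on $A$. If $P\in A(K)$ generates a Zariski dense subgroup of $A$, then
\begin{equation}\label{EqLS1}
\hat h_L(P)\ge 3^{-140g^2}\,\frac{\max\{h(A),1\}}{(g(B)+1)^{4g+2}}
\end{equation}
and
\begin{equation}\label{EqLS2}
\hat h_L(P)\ge 3^{-1388g^2\gon(B)^2}\max\Big\{\frac{h(A)}{\gon(B)},1\Big\}.
\end{equation}
\end{thm}

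The heights in \cite{GG26} are ours divided by $\gon(B)$, and the constants there satisfy $c_0(g)>3^{6144g^3}$ and $c_0'(g)<3^{-2304g^2}$. Hence Theorems~\ref{ThmTorsion} and~\ref{ThmLS} imply all four inequalities of \cite[Thm.~1.3 and Thm.~1.5]{GG26}.

\subsection{Strategy of the proof}

We show that the rational points of small height lie on a divisor in $|mL|$, for an explicit $m$. If they do not, then $N=h^0(A,mL)$ of them, say $x_1,\dots,x_N$, satisfy $\det(\theta_a(x_j))\ne0$, where the $\theta_a$ are the theta functions of level $m$. Consider two functions on the base curve. The first, $F$, is the normalized logarithm of the norm of this determinant. The second, $G$, is the fiberwise mean of the logarithmic size of the theta functions of level $2$. The curvature of $F+G$ is controlled by $h(A)$ and by the heights of the $x_j$.

At a place of potentially good reduction, half of the rows of the determinant vanish to an order proportional to $m$. At any other bad place, let $\mu$ be the least positive value of the monodromy form. The theta series show that $F$ and $G$ have logarithmic poles, with coefficients of size at least $m/\mu$ (if $\mu<m$) and $\mu$ respectively. So {\it every} bad place contributes at least a multiple of $\sqrt m$, whereas the Arakelov inequality allows it to contribute only $g/2$. For large $m$ this contradicts Stokes' formula, and B\'ezout's theorem then counts the points.

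To bound the torsion without assuming that a bad place exists, choose a good place $v$ and replace $x\in A(K)$ by $(x,x(v))\in(A\times A_v)(K)$. At $v$ these points fall into the diagonal, and this makes the determinant vanish just as at a potentially good place.

Several ideas are borrowed. Playing the bad places against the Arakelov inequality is the method of \cite{HS88}. In higher dimension, Looper--Yap \cite{LY26} already use determinants of sections, in a dynamically constructed basis, and they exploit the potentially good places. Interpolation determinants are due to Laurent; see \cite{Lau94}. The estimate for $G$ adapts the approach of Bost and Autissier \cite{Aut13} to Masser's matrix lemma. The balance between $\mu$ and $1/\mu$ parallels the treatment of component groups in \cite{GG26}. We also follow that paper for the induction on abelian subvarieties in \S\ref{SubsecTorsion}, and for the deductions in \S\ref{SubsecLS1}--\ref{SubsecLS2}, including its ``Zarhin's box''. What is new, to our knowledge, is the use of $F+G$ at one finite level and the product with a constant fiber. No result of \cite{LY26,GG26,Gu26,Hua26} is used.

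\subsection{Organization of the paper}

The standard facts that we quote are stated in \S\ref{SecPrelim} and at the start of \S\ref{SecDegeneration}. The central inequality is stated in \S\ref{SecStatement} and proved in \S\ref{SecProof}. Theorems~\ref{ThmTorsion} and~\ref{ThmLS} are deduced from it in \S\ref{SecMain}.

\section{Notation and preliminaries}\label{SecPrelim}

\subsection{Notation regarding $K$ and $A$}

The curve $B$, a map to $\mathbb{P}^1$, the pair $(A,L)$ and any finite set of rational points descend to an algebraically closed subfield of $k$ that embeds in $\C$. Extending an algebraically closed constant field preserves genus, gonality and heights, and commutes with the trace \cite[\S6]{Con06}. So from now on $k=\C$.

The letter $L$ denotes a symmetric ample line bundle on $A$, and tensor powers are written additively. Abelian subvarieties and divisors of $A$ are understood to be defined over $K$. Let $U\subseteq B$ be the locus of good reduction and put $\fb=\#(B\setminus U)$. Then $(A,L)$ extends to an abelian scheme $p\colon\cA\to U$ with a line bundle $\cL$ rigidified along the zero section. We denote the fibers by $(A_b,L_b)$, and view points of $A(K)$ as sections.

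For a symmetric matrix $R$ put $R[\beta]=\beta^{\mathrm t}R\beta$. We set $\ddc=\frac{i}{2\pi}\partial\bar\partial$.

\subsection{Theta functions}\label{SubsecTheta}

See \cite[Ch.~2--3]{BL04} for background. Let $\Lambda$ be the period lattice of a fiber $A_b$, with the alternating form of $L_b$. A {\it marking} is a basis of a primitive Lagrangian sublattice of $\Lambda$, completed to a symplectic basis of $\Lambda\otimes\Q$. It gives coordinates
\[
z=\alpha+\tau\beta\in\C^g,\qquad \alpha,\beta\in\R^g,
\]
on $\operatorname{Lie}A_b$, where $\tau$ is symmetric and $Y:=\Im\tau$ is positive definite. The elements of $\Lambda$ have rational coordinates $(\alpha,\beta)$, and those with $\beta=0$ form $\Z^g$. The image $\Pi$ of $\Lambda$ under $(\alpha,\beta)\mapsto\beta$ is a subgroup of $\Z^g$. Its index is the Pfaffian of the form, that is, $h^0(A,L)$.

Let $m\ge2$ be even. As $L$ is symmetric, $mL_b$ has trivial semi-character. Its sections are therefore the entire functions with
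\[
\theta(z+\alpha+\tau\beta)=\exp\big(-\pi im(\alpha\cdot\beta+\tau[\beta]+2\beta\cdot z)\big)\,\theta(z)\qquad\text{for }(\alpha,\beta)\in\Lambda .
\]
Expand such a function as $\sum_{n\in\frac1m\Z^g}c_n\exp(\pi im(\tau[n]+2n\cdot z))$. The condition becomes $c_{n+\beta}=c_n\exp(\pi im\,\alpha\cdot(2n+\beta))$. Since $\frac1m\Z^g/\Pi$ has $h^0(A,mL)$ elements, we get a basis
\[
\theta_a(z)=\sum_{n\in a}c_n\exp\big(\pi im(\tau[n]+2n\cdot z)\big),\qquad a\in\tfrac1m\Z^g/\Pi,
\]
in which the $c_n$ have modulus $1$ and do not depend on $\tau$.

The canonical metric is $\|\theta(z)\|=|\theta(z)|\exp(-\pi mY[\beta])$. Completing the square gives
\begin{equation}\label{EqGauss}
\|\theta_a(z)\|\le\sum_{n\in a}\exp\big(-\pi mY[n+\beta]\big).
\end{equation}
We take $L^2$-products with respect to $\mathrm{d}\alpha\,\mathrm{d}\beta$, the Haar measure of mass $h^0(A,L)$. Integrating first in $\alpha$ shows that the $\theta_a$ are orthogonal, with squared norm $\int_{\R^g}\exp(-2\pi mY[\beta])\,\mathrm{d}\beta$. Thus
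\begin{equation}\label{EqONB}
\big(\det(2mY)^{1/4}\,\theta_a\big)_a\quad\text{is an orthonormal basis of }H^0(A_b,mL_b).
\end{equation}

Locally on $U$ a marking extends by parallel transport. Then $\tau$ is holomorphic in $b$, and the $\theta_a$ form a holomorphic frame of $p_*(m\cL)$.

\subsection{Heights}

The forms $\kappa=-\ddc\log\det Y$ on $U$ and $\omega=2\pi\,\ddc\, Y[\beta]$ on $\cA$ are semi-positive and independent of the marking. They are the curvature of the Hodge line bundle and the Betti form of $L$. They compute the heights:
\begin{equation}\label{EqHeights}
\int_U\kappa=h(A),\qquad\qquad \int_Ux^*\omega=\hat h_L(x)\quad\text{for }x\in A(K).
\end{equation}
The first formula holds because the Hodge metric has logarithmic singularities \cite[Ch.~V, \S4]{FC90}. It shows that $h$ is non-negative, additive in products and invariant under isogeny. The second is \cite[Thm.~B]{GV25} for the endomorphism $[2]$; see also \cite[\S3]{CGHX21}. For a torsion point it is immediate, because $\beta$ is then locally constant and $Y[\beta]$ is harmonic.

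The {\it Arakelov inequality} \cite[\S3]{Del87} states that $h(A)\le\frac g2\max\{0,\,2g(B)-2+\fb\}$. It is usually formulated for semi-stable $A$. The general case follows by passing to $K(A[3])$, since this cover is \'etale over $U$ and multiplies both $h(A)$ and the Euler characteristic of $U$ by its degree. We only use the consequence
\begin{equation}\label{EqArakelov}
h(A)\le \dim A\cdot\big(g(B)+\fb/2\big).
\end{equation}

\subsection{Zarhin's trick}\label{SubsecZarhin}

Put $Z=(A\times A^\vee)^4$. There is a $K$-isogeny $\psi\colon A^8\to Z$ along which the polarization of $L^{\boxtimes8}$ descends to a principal polarization $\lambda$; see \cite[Rmk.~16.12]{Mil86}. Let $L_Z$ be the pullback of the Poincar\'e bundle by $(1,\lambda)$. It is symmetric, ample and defined over $K$, and it induces $2\lambda$. Hence
\begin{equation}\label{EqZarhinHeight}
\hat h_{L_Z}(\psi(x_1,\dots,x_8))=2\sum\nolimits_i\hat h_L(x_i).
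\end{equation}
By Riemann--Roch, an abelian subvariety $Z'\subseteq Z$ of dimension $r$ satisfies
\begin{equation}\label{EqZarhinDegree}
\deg_{mL_Z}Z'\ge r!\,(2m)^r,\qquad\text{with equality for }Z'=Z.
\end{equation}

\section{Review of degenerations at the bad places}\label{SecDegeneration}

Let $v\in B\setminus U$, with local coordinate $t$. Let $e$ be the order of the local monodromy on $A[3]$. The powers of a $2g\times2g$ matrix over $\mathbb{F}_3$ span a space of dimension at most $2g$, so $e\le9^g$. Put $t=w^e$. By Raynaud's criterion \cite[Exp.~IX, 4.7]{SGA7}, the identity component $\cG$ of the N\'eron model over the $w$-disc is semi-abelian. There are two cases.

\subsection{Potentially good places}\label{SubsecPotGood}

Suppose that $\cG$ is an abelian scheme. By the N\'eron property, the rotation $w\mapsto\exp(2\pi i/e)w$ lifts to $\cG$. On the central fiber $\cG_0$ it induces an automorphism $\gamma$, which preserves the polarization and fixes the specialization of every point of $A(K)$. The action of $\gamma$ on $H_1(\cG_0,\Z)$ generates the local monodromy group. Since $v$ is bad, the N\'eron--Ogg--Shafarevich criterion gives $\gamma\ne1$.

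\subsection{Toric places}\label{SubsecToric}

Suppose that $\cG_0$ has a non-trivial toric part; we then call $v$ {\it toric}. Write $w=\exp(2\pi i\zeta)$ and $y=\Im\zeta$, so that $\log|w|^2=-4\pi y$. Choose a marking whose Lagrangian contains the vanishing cycles. This Lagrangian is fixed pointwise by the monodromy around $w=0$. We use the standard description of a semi-stable degeneration (see \cite[Exp.~IX]{SGA7} and \cite[Ch.~II--III]{FC90}). First,
\[
\tau=\zeta Q+\tau_0(w),
\]
where $Q\neq0$ is a rational positive semi-definite matrix and $\tau_0$ is holomorphic at $w=0$. Second, the coordinates $z$ trivialize $\operatorname{Lie}\cG$ over the disc, so each section of $\cG$ lifts to a $\C^g$-valued function holomorphic at $w=0$.

\begin{lemma}\label{LemmaToric}
At a toric place the following hold as $y\to\infty$.
\begin{enumerate}
\item[(i)] $Y\ge(y-y_0)Q+cI$ for some constants $y_0,c>0$, and $\log\det Y=O(\log y)$.
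\item[(ii)] $Q\Pi\subseteq\Z^g$.
\item[(iii)] Each $x\in A(K)$ has a lift $z=\alpha+\tau\beta$ for which $Q\beta$ tends to a point of $\Z^g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix a large $y_0$. The matrix $Y-(y-y_0)Q=y_0Q+\Im\tau_0(w)$ is harmonic in $w$ and positive definite on the circle $y=y_0$. The minimum principle gives the first claim. The second follows, since also $Y=O(y)$.

(ii) The fibers over $\zeta$ and $\zeta+1$ are the same torus, with the same coordinates $z$. Under $\zeta\mapsto\zeta+1$ a period $\alpha+\tau\beta$ changes by $Q\beta$. So $Q\beta$ is a real period, and it lies in $\Z^g$.

(iii) A positive multiple of $x$ is a section of $\cG$. Hence $x$ has a lift $z=\alpha_0+\tau\beta_0+z_0(w)$, with $\alpha_0,\beta_0\in\Q^g$ and $z_0$ holomorphic at $0$. As in (ii), $Q\beta_0=z(\zeta+1)-z(\zeta)$ lies in $\Z^g$. Now $\beta-\beta_0=Y^{-1}\Im z_0$, so (i) gives
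\[
(y-y_0)\,Q[\beta-\beta_0]\le Y[\beta-\beta_0]=Y^{-1}[\Im z_0]=O(1).
\]
Thus $Q[\beta-\beta_0]\to0$, and $Q\beta\to Q\beta_0$.
\end{proof}

\section{Statement of a first bound for small rational points}\label{SecStatement}

\begin{defn}\label{DefnThin}
Let $L_0$ be an ample line bundle on a complex abelian variety $A_0$. A subset of $A_0$ is \emph{thin} if it is killed by a non-zero homomorphism $f\colon A_0\to C$ of abelian varieties such that $4L_0-f^*M$ is nef for some ample line bundle $M$ on $C$.
\end{defn}

\begin{thm}\label{ThmFirstBound}
Assume $1\le\dim A\le d$, and let $m\ge16d^2$ be even. Let $\Sigma\subseteq A(K)$ be a set lying on no divisor in $|mL|$. Let $S\subseteq U$ be a finite set such that $\Sigma$ specializes to a thin subset of $(A_v,L_v)$ for each $v\in S$. Then
\begin{equation}\label{EqFirstBound}
\frac{\sqrt m}{32\cdot9^d}\,\fb+\frac{m}{40d}\,\#S\ \le\ h(A)+m\sup_{x\in\Sigma}\hat h_L(x).
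\end{equation}
\end{thm}

We will use the theorem through the following corollary.

\begin{cor}\label{CorDivisor}
Assume $1\le\dim A\le d$.
\begin{enumerate}
\item[(i)] Let $m=(16d\cdot9^d)^2(g(B)+1)$. If a subset of $A(K)_{\tor}$ has thin specialization at some $v\in U$, then it lies on a divisor in $|mL|$.
\item[(ii)] Let $m=(64d\cdot9^d)^2(g(B)+1)^2$, and assume $\fb\ge1$. Then the points $x\in A(K)$ with $\hat h_L(x)\le d(g(B)+1)\fb/m$ lie on a single divisor in $|mL|$.
\end{enumerate}
\end{cor}

\begin{proof}
Otherwise \eqref{EqFirstBound} applies. In case (i), with $S=\{v\}$, it gives $h(A)>d\fb/2+d\,g(B)$. In case (ii), with $S=\emptyset$, it gives $h(A)\ge d(g(B)+1)\fb$. Both contradict \eqref{EqArakelov}.
\end{proof}

\section{Proof of the first bound}\label{SecProof}

Keep the hypotheses of Theorem~\ref{ThmFirstBound}, and put $g=\dim A$ and $N=h^0(A,mL)$. No non-zero section of $mL$ vanishes on $\Sigma$. So there are $x_1,\dots,x_N\in\Sigma$ for which the evaluation map $p_*(m\cL)\to\bigoplus_jx_j^*(m\cL)$ is an isomorphism outside a finite subset of $U$.

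\subsection{Two functions on the base curve}

For $b\in U$, let $(s_a)$ and $(s'_a)$ be orthonormal bases of $H^0(A_b,mL_b)$ and $H^0(A_b,2L_b)$. Define
\[
F(b)=\frac1N\log\big\|\det\big(s_a(x_j(b))\big)\big\|^2,\qquad
G(b)=\operatorname*{mean}_{x\in A_b}\ \log\sum\nolimits_a\|s'_a(x)\|^2 .
\]
Neither function depends on the bases. The function $F$ is smooth outside a finite subset of $U$, where it tends to $-\infty$. The function $G$ is smooth on $U$, because $2L_b$ has no base point.

\begin{lemma}\label{LemmaCurvature}
Where $F$ is finite, we have $\ddc(F+G)\ge-\kappa-\frac mN\sum_jx_j^*\omega$.
\end{lemma}

\begin{proof}
Let $z_j=\alpha_j+\tau\beta_j$ be local holomorphic lifts of the $x_j$. By \eqref{EqONB},
\[
F=\frac1N\log\big|\det(\theta_a(z_j))\big|^2+\frac12\log\det(2mY)-\frac{2\pi m}{N}\sum\nolimits_jY[\beta_j].
\]
The first term is harmonic, so $\ddc F=-\frac12\kappa-\frac mN\sum_jx_j^*\omega$. Likewise, with the theta functions of level $2$, the function $G$ is the mean over $(\alpha,\beta)\in\R^{2g}/\Lambda$ of
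\[
\log\sum\nolimits_a|\theta_a(\alpha+\tau\beta)|^2+\frac12\log\det(4Y)-4\pi Y[\beta].
\]
For fixed $(\alpha,\beta)$, the first term is subharmonic in $b$ and the last is harmonic. So $\ddc G\ge-\frac12\kappa$.
\end{proof}

\subsection{Estimate at good and potentially good places}

For $v\in S$ put $e=1$ and $w=t$, and let $\cG$ be the restriction of $\cA$ to a disc around $v$.

\begin{prop}\label{PropGood}
If $v\in S$, or if $v$ is bad and potentially good, then near $v$
\[
F+G\le\frac{m}{40d}\log|w|^2+O(1).
\]
\end{prop}

\begin{proof}
The bundle $\cL$ and its canonical metric extend to the abelian scheme $\cG$. In particular $G$ is bounded near $w=0$. Let $(A_0,L_0)$ be the central fiber.

The specialization of $\Sigma$ in $A_0$ is thin. For $v\in S$ this is assumed. Otherwise take $f=\gamma-1$ and $M=L_0$, with $\gamma$ from \S\ref{SubsecPotGood}. The parallelogram law shows that $4L_0-f^*L_0$ is numerically equivalent to $(\gamma+1)^*L_0$, which is nef.

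Let $f$ and $M$ be as in Definition~\ref{DefnThin}. On the non-zero abelian variety $f(A_0)$, take an effective divisor of class $M$ and translate it so that it contains $0$. Its pullback $E$ to $A_0$ contains $\ker f$. Moreover $5L_0-E$ is ample, hence effective. So some non-zero section of $5L_0$ vanishes on $\ker f$. Since $H^1(A_0,5L_0)=0$, it extends to a section $\sigma$ of $5\cL$ over a small disc, and $\|\sigma(x_j)\|=O(|w|)$ for all $j$.

Put $r=\lfloor m/(10d)\rfloor\ge m/(20d)$. Multiply a frame of the direct image of $(m-5r)\cL$ by $\sigma^r$. This gives
\[
(1-5r/m)^gN\ \ge\ \big(1-\tfrac1{2d}\big)^dN\ \ge\ N/2
\]
sections of $m\cL$ that are linearly independent on $A_0$. Complete them to a frame near $w=0$. Its Gram matrix is continuous and invertible, so computing $F$ in this frame changes it by $O(1)$. At least $N/2$ rows of the resulting determinant are $O(|w|^r)$, and the others are bounded. Hence $F\le\frac r2\log|w|^2+O(1)$.
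\end{proof}

\subsection{Estimate at toric places}

\begin{prop}\label{PropToric}
If $v$ is toric, then near $v$
\[
F+G\le\Big(\frac{\sqrt m}{32}+o(1)\Big)\log|w|^2 .
\]
\end{prop}

\begin{proof}
Use the notation of \S\ref{SubsecToric}. As $Q$ is rational and non-zero, it has a least positive value $\mu=Q[\xi]$ on $\Z^g$. By \eqref{EqGauss}, \eqref{EqONB} and Lemma~\ref{LemmaToric}(i), the orthonormal theta basis of level $m$ satisfies
\begin{equation}\label{EqDecay}
\log\|s_a(\alpha+\tau\beta)\|^2\le-2\pi m(y-y_0)\inf_{n\in a}Q[n+\beta]+O(\log y),
\end{equation}
uniformly in $\alpha$ and $\beta$. The same holds at level $2$.

\smallskip
\noindent\boxed{\text{The function $G$}}\ \ Let $\delta(\beta)=\inf\{Q[n+\beta]^{1/2}:n\in\frac12\Z^g\}$. For $\xi'\in\Z^g$ we have $Q[\xi+2\xi']\ne0$, since otherwise $Q[\xi']=\mu/4$. So the triangle inequality gives
\[
\delta(\beta)+\delta(\beta+\xi/4)\ \ge\ \frac14\inf_{\xi'\in\Z^g}Q[\xi+2\xi']^{1/2}\ \ge\ \frac{\sqrt\mu}4 .
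\]
Thus the mean of $\delta$ is at least $\sqrt\mu/8$, and the mean of $\delta^2$ is at least $\mu/64$. Since $\log|w|^2=-4\pi y$, the bound \eqref{EqDecay} at level $2$ yields
\begin{equation}\label{EqG}
G\le\Big(\frac\mu{64}+o(1)\Big)\log|w|^2 .
\end{equation}
Also $F\le O(\log y)$ by \eqref{EqDecay}. This proves the proposition if $\mu\ge m$, because $m/64\ge\sqrt m/32$. Assume from now on that $\mu<m$.

\smallskip
\noindent\boxed{\text{The function $F$}}\ \ By Lemma~\ref{LemmaToric}(ii), there is a homomorphism
\[
\chi\colon\tfrac1m\Z^g/\Pi\longrightarrow\R/\Z,\qquad n\longmapsto\xi^{\mathrm t}Qn .
\]
It is non-trivial, since $\chi(\xi/m)=\mu/m$. Let $\langle\cdot\rangle$ denote the distance to the nearest integer. From $1-\cos(2\pi s)\le20\langle s\rangle^2$ and $\sum_a\cos(2\pi\chi(a))=0$ we get
\[
\frac1N\sum\nolimits_a\langle\chi(a)\rangle^2\ge\frac1{20}.
\]
Lift each $x_j$ to $\alpha_j+\tau\beta_j$ as in Lemma~\ref{LemmaToric}(iii), so that $\xi^{\mathrm t}Q\beta_j$ tends to an integer. By Cauchy--Schwarz, uniformly for $n\in a$,
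\[
\big(\mu\,Q[n+\beta_j]\big)^{1/2}\ \ge\ |\xi^{\mathrm t}Q(n+\beta_j)|\ \ge\ \langle\chi(a)\rangle-o(1).
\]
Hence \eqref{EqDecay} bounds all entries in the row $a$ of the determinant:
\[
\log\|s_a(x_j)\|^2\le\Big(\frac{m\langle\chi(a)\rangle^2}{2\mu}+o(1)\Big)\log|w|^2 .
\]
Expanding the determinant, we obtain
\begin{equation}\label{EqF}
F\le\Big(\frac m{40\mu}+o(1)\Big)\log|w|^2 .
\end{equation}
Finally, add \eqref{EqG} and \eqref{EqF}, and note that $\frac\mu{64}+\frac m{40\mu}\ge2\sqrt{m/2560}\ge\sqrt m/32$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmFirstBound}}

Put $u=F+G$. Let $S'$ be the finite set consisting of the bad places, the points of $S$ and the poles of $F$. For $v\in S'$ set
\[
c_v=\frac{\sqrt m}{32\cdot9^d}\ \text{ if $v$ is bad},\qquad c_v=\frac m{40d}\ \text{ if }v\in S,\qquad c_v=0\ \text{ otherwise}.
\]
We have $t=w^e$ with $e\le9^d$, and $m/(40d)\ge\sqrt m/32$. So Propositions~\ref{PropGood} and~\ref{PropToric} give $u\le(c_v+o(1))\log|t|^2$ near every $v\in S'$.

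Let $u_v(r)$ be the mean of $u$ on the circle $\log|t|^2=-r$ around $v$. Then $u_v(r)\le-(c_v+o(1))r$, and therefore $\liminf_{r\to\infty}u_v'(r)\le-c_v$. Let $\Omega$ be the complement in $B$ of the small discs $\log|t|^2<-r_v$, for $v\in S'$. By Stokes' formula, Lemma~\ref{LemmaCurvature} and \eqref{EqHeights},
\[
\sum_{v\in S'}u_v'(r_v)=\int_\Omega\ddc u\ \ge\ -h(A)-\frac mN\sum_j\hat h_L(x_j).
\]
Letting each $r_v$ tend to infinity along a suitable sequence gives \eqref{EqFirstBound}. \qed

\section{Proofs of the main results}\label{SecMain}

\subsection{A zero estimate}

The next lemma is the case without multiplicities of the classical zero estimate of Masser--W\"ustholz, Moreau and Philippon; see \cite{Phi86}. We recall its proof, which also shows that the subvariety is defined over $K$. Write $\Sigma[i]$ for the set of sums of $i$ elements of $\Sigma$, with $\Sigma[0]=\{0\}$.

\begin{lemma}\label{LemmaZero}
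Let $g=\dim A\ge1$, and let $\Sigma\subseteq A(K)$ be a finite set containing $0$. If $\Sigma[g]$ lies on a divisor $D\in|mL|$, then there is an abelian subvariety $A'\ne A$ with
\[
\#\Big(\frac{\Sigma+A'}{A'}\Big)\cdot\deg_{mL}A'\le\deg_{mL}A .
\]
\end{lemma}

\begin{proof}
The closed sets $X_i=\bigcap_{x\in\Sigma[i]}(D-x)$ satisfy $D=X_0\supseteq\dots\supseteq X_g\ni0$. So $\dim X_i=\dim X_{i+1}$ for some $i<g$. Let $V$ be the union of the geometric components of $X_{i+1}$ of maximal dimension, and let $A'$ be the identity component of its stabilizer. Both are defined over $K$, and $A'\ne A$.

Consider $W=\{x\in A_{\bar K}:x+V\subseteq X_i\}$, which contains $\Sigma$. For $x\in W$, the set $x+V$ is a union of components of $X_i$, so it has finitely many possible values. Hence $W$ is a finite union of cosets of $A'$.

On the other hand, $W=\bigcap_{x\in V(\bar K)}(X_i-x)$ is an intersection of translates of $D$, and finitely many of them suffice. Cutting an irreducible variety by such a translate either leaves it unchanged or produces components whose degrees, with respect to $mL$, add up to at most its degree. So the degrees of the components of $W$ add up to at most $\deg_{mL}A$.
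\end{proof}

\subsection{Proof of Theorem~\ref{ThmTorsion}}\label{SubsecTorsion}

Let $T$ be a finite subgroup of $A(K)$. Let $(Z,L_Z)$ be as in \S\ref{SubsecZarhin}. Then $Z$ is traceless and $T^4\subseteq Z(K)$. Fix $v\in U$, view the fiber $Z_v$ as a constant abelian variety over $K$, and set
\[
Z^+=Z\times Z_v,\qquad L^+=L_Z\boxtimes L_{Z,v},\qquad T^+=\{(x,x(v)):x\in T^4\}\subseteq Z^+(K).
\]
Put $d=\dim Z^+=16g$ and $m=(16d\cdot9^d)^2(g(B)+1)$. We prove by induction on $\dim H$ that
\begin{equation}\label{EqInduction}
\#(T^+\cap H)\le\deg_{mL^+}H\qquad\text{for every abelian subvariety }H\subseteq Z^+ .
\end{equation}

\noindent\boxed{\text{Base step}}\ \ For $H=0$ both sides equal $1$.

\smallskip
\noindent\boxed{\text{Induction step}}\ \ Let $H\ne0$. As $Z$ is traceless, $Z$ and $Z_v$ have no common isogeny factor over $K$. So $H$ is the product of an abelian subvariety of $Z$ and one of $Z_v$. It has good reduction at $v$, and its fiber $H_v\subseteq Z_v\times Z_v$ is a non-zero product, which cannot lie in the diagonal. Thus the homomorphism
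\[
f\colon H_v\longrightarrow Z_v,\qquad(x,x')\longmapsto x-x'
\]
is non-zero, and it kills the specialization of $T^+\cap H$. By the parallelogram law, $2L^+_v-f^*L_{Z,v}$ is numerically the pullback of $L_{Z,v}$ under $(x,x')\mapsto x+x'$, so it is nef on $H_v$. Hence $T^+\cap H$ has thin specialization at $v$.

By Corollary~\ref{CorDivisor}(i) for $(H,L^+|_H)$, the group $T^+\cap H$ lies on a divisor of $H$ of class $mL^+|_H$. Lemma~\ref{LemmaZero} then gives $H'\subsetneq H$ with
\[
\frac{\#(T^+\cap H)}{\#(T^+\cap H')}\cdot\deg_{mL^+}H'\le\deg_{mL^+}H .
\]
So \eqref{EqInduction} for $H'$ implies \eqref{EqInduction} for $H$.

\smallskip
Now take $H=Z^+$. Since $L^+$ induces twice a principal polarization, we get
\[
(\#T)^4\le d!\,(2m)^d\le(2dm)^{16g}.
\]
As $2dm=2^{21}g^3\,3^{64g}(g(B)+1)\le3^{78g}(g(B)+1)$, the theorem follows. \qed

\subsection{Proof of \eqref{EqLS1} in Theorem~\ref{ThmLS}}\label{SubsecLS1}

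\subsubsection{Case: $\fb=0$}
Here $\hat h_L(P)=\deg P^*\cL$ is a non-negative integer. A point of height $0$ has a positive multiple in $\Tr_{K/\C}(A)(\C)$, by \cite[Thm.~9.15]{Con06}. Our hypotheses exclude this, so $\hat h_L(P)\ge1$. This suffices, because $\max\{h(A),1\}\le g(g(B)+1)$ by \eqref{EqArakelov}.

\subsubsection{Case: $\fb\ge1$}
Let $Z$, $L_Z$ and $\psi$ be as in \S\ref{SubsecZarhin}. The bad places of $Z$ are those of $A$. Put
\[
d=8g,\qquad m=(64d\cdot9^d)^2(g(B)+1)^2,\qquad n=(2dm)^g,
\]
and consider the box
\[
\Sigma=\{\psi(a_1P,\dots,a_8P):a_i\in\Z,\ 0\le a_i\le n\}.
\]

We claim that $\Sigma[d]$ lies on no divisor in $|mL_Z|$. Otherwise Lemma~\ref{LemmaZero} and \eqref{EqZarhinDegree} give an abelian subvariety $Z'$, of codimension $c\ge1$, such that the image of $\Sigma$ in $Z/Z'$ has at most $(2dm)^c$ elements. Let $\varphi_1,\dots,\varphi_8\colon A\to Z/Z'$ be the components of $\psi$ modulo $Z'$. Choose a maximal $\Z$-linearly independent subfamily, with $r$ members. Their images generate $Z/Z'$, so $rg\ge c$. Their values at $P$ are linearly independent, because $\Z P$ is dense in $A$. So the image of $\Sigma$ has at least $(n+1)^r>(2dm)^c$ elements. This contradiction proves the claim.

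By \eqref{EqZarhinHeight}, the points of $\Sigma[d]$ have height at most $16d^2n^2\hat h_L(P)$. The claim, Corollary~\ref{CorDivisor}(ii) and \eqref{EqArakelov} therefore give
\[
16d^2n^2\,\hat h_L(P)>\frac{d(g(B)+1)\fb}m\ge\frac{8\max\{h(A),1\}}m .
\]
In other words,
\[
\hat h_L(P)>\frac{\max\{h(A),1\}}{d\,(2dm)^{2g+1}} .
\]
We have $2dm=2^{22}g^3\,3^{32g}(g(B)+1)^2\le3^{46g}(g(B)+1)^2$ and $d\cdot3^{46g(2g+1)}\le3^{140g^2}$. This proves \eqref{EqLS1}. \qed

\subsection{Proof of \eqref{EqLS2} in Theorem~\ref{ThmLS}}\label{SubsecLS2}

Put $\ell=\gon(B)$, and choose a subfield $K_0=\C(\mathbb{P}^1)$ of $K$ with $[K:K_0]=\ell$.

We first remove the constant part. Let $C\subseteq A$ be the image of the trace, and let $A'$ be its orthogonal complement with respect to $L$. Then $A'$ is non-zero and traceless, and $h(A')=h(A)$. All torsion points of $C$ are $K$-rational, so the finite group $A'\cap C$ lies in $A'(K)$. Its order $n_1$ is at most $3^{312g^2\ell^2}$, by \eqref{EqTorsionGon}. Multiplication by $n_1$ on $A$ factors as an isogeny $A\to A'\times C$ followed by addition. Let $(P',P'')$ be the image of $P$ under this isogeny. Then $\Z P'$ is dense in $A'$, and
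\[
n_1^2\,\hat h_L(P)=\hat h_L(P')+\hat h_L(P'')\ge\hat h_L(P').
\]

Next let $A_1=\operatorname{Res}_{K/K_0}A'$, which is traceless of dimension at most $g\ell$. Over $\bar K_0$ it is the product of the $\ell$ conjugates of $A'$. The exterior product of the conjugates of $L|_{A'}$ descends to a symmetric ample line bundle $L_1$ on $A_1$. The point $P_1\in A_1(K_0)$ corresponding to $P'$ satisfies $\hat h_{L_1}(P_1)=\hat h_L(P')$, where the first height is taken over $K_0$ and the second over $K$.

Let $A_2$ be the identity component of the Zariski closure of $\Z P_1$. Let $n_2$ be the order of $P_1$ in the traceless quotient $A_1/A_2$. Theorem~\ref{ThmTorsion} over $K_0$ gives $n_2\le3^{312g^2\ell^2}$. The point $n_2P_1$ generates a dense subgroup of $A_2$. The projection $A_2\otimes_{K_0}K\to A'$ is surjective, since its image contains $n_2P'$. Hence $A_2\ne0$, and its Faltings height over $K_0$ is at least $h(A)/\ell$. Applying \eqref{EqLS1} to $A_2/K_0$, we obtain
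\[
(n_1n_2)^2\,\hat h_L(P)\ \ge\ \hat h_{L_1}(n_2P_1)\ \ge\ 3^{-140g^2\ell^2}\max\{h(A)/\ell,\,1\}.
\]
Since $4\cdot312+140=1388$, this proves \eqref{EqLS2}. \qed

\end{document}
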